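# The Localization of Wave Functions for Nonlocal Random Operators on the Line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schrödinger operators on the real line with a nonlocal kinetic energy and a random potential of alloy type are considered. Their spectrum is shown to be almost surely pure point, at all energies and for arbitrarily weak disorder. The result covers the fractional Laplacian of every positive order and the relativistic kinetic energy. The eigenfunctions decay polynomially in the first case and exponentially in the second. The proof rests on a deterministic criterion which requires only short barriers and uses no transfer matrices.

**Contents**

1. Introduction
2. Preliminaries
3. The Commutator with a Step Function
4. Resolvent Estimates in the Presence of Barriers
5. Construction of Barriers
6. Analysis of the Random Operator

Appendix A. Proof of the A-Priori Estimates

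## 1. Introduction

A quantum particle in a one-dimensional disordered medium is expected to be trapped at every energy, however weak the disorder. For the kinetic energy $p^2$, where $p=-i\,d/dx$, this *Anderson localization* is a classical theorem (see [9, 14, 5]). Relativistic particles and Lévy flights, however, lead to the nonlocal kinetic energies $\sqrt{p^2+M^2}$ and $|p|^\alpha$ (see [3]). One thus arrives at the operator
$$
H_\omega=\psi(p)+\sum_{n\in\mathbb Z}\omega_n\,u(x-n)\qquad\text{on }L^2(\mathbb R), \tag{1.1}
$$
where the $\omega_n$ are independent random couplings.

This paper addresses the question whether (1.1) is localized throughout its spectrum. The standard one-dimensional methods are not available, because the eigenvalue equation is not a differential equation. There are no transfer matrices of finite size, and the operator which couples two half-lines has infinite rank. For $\psi=|p|^\alpha$ with $\alpha\le1$, the kernel of this coupling is not even integrable at large distances.

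Most earlier work concerns the lattice. There, localization at all energies for power-law hopping was conjectured by Yeung and Oono [19]. Jakšić and Molchanov [11] obtained pure point spectrum for decay exponents larger than eight, using high peaks of the potential. The fractional moment method treats long-range hopping at large disorder or extreme energies [2, 6]. For fractional operators in the continuum, Lifshitz tails are known [12]. To our knowledge, localization at all energies has not been proved for (1.1) with a nonlocal kinetic energy.

We prove it for a general class of even symbols $\psi$ which increase with $|p|$. The function $u$ is non-negative, bounded and compactly supported, and its support may be arbitrarily small. The law of the couplings is absolutely continuous, with a compact support containing zero. Then, almost surely, the following holds (Theorems 6.3 and 6.4):

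- The spectrum of $H_\omega$ is pure point.
- For $\psi=|p|^\alpha$ with any $\alpha>0$, every eigenfunction $f$ satisfies $|x|^\beta f\in L^2$ for all $0\le\beta<\alpha$.
- For $\psi=\sqrt{p^2+M^2}$ with $M>0$, every eigenfunction decays exponentially.

We do not prove dynamical localization, and we do not treat Bernoulli couplings.

The argument has three steps. Write $T=\psi(p)$, and let $\theta$ be a smooth step function. If $(H_\omega-z)f$ vanishes on the support of $\theta$, then
$$
\theta f=(H_\omega-z)^{-1}\,[T,\theta]\,f .
$$
Thus the solution beyond the step is determined by the commutator. In the first step we factorize $[T,\theta]=B^*D$ into operators of Hilbert–Schmidt type. The vector $Df$ takes over the role of the Cauchy data. A weak $L^1$ estimate in the energy controls how much these data can grow from one point to another, independently of the distance.

In the second step we place the step functions inside *barriers*, that is, intervals on which the operator agrees with one having a spectral gap at the given energy. Barriers have long been used to exclude continuous spectrum (see [16, 13], and [18] for barriers made of spectral gaps). Here they are very weak, because the power-law tails of $T$ pass over them. We show nevertheless that one barrier of width $\sqrt k$ at distance about $2^k$ on each side, for every large $k$, makes the Green's function square integrable at almost every energy.

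In the third step we show that the random potential contains such barriers, by opening a gap through Bragg reflection. The method of Simon and Wolff [17], in the operator form due to Howland [10], then gives pure point spectrum.

Section 2 fixes the setting. The commutator is analyzed in Section 3, and the deterministic criterion is proved in Section 4. Barriers are constructed in Section 5. Section 6 contains the main theorems and the examples. The appendix proves two a-priori estimates.

## 2. Preliminaries

We write $\langle x\rangle=(1+x^2)^{1/2}$ and $\hat f(\xi)=\int f(x)e^{-i\xi x}dx$. The Hilbert–Schmidt norm is denoted by $\|\cdot\|_2$, and $\mathcal H^m$ is the Sobolev space of order $m$.

### 2.1. Nonlocal Kinetic Energies

**Definition 2.1.** Let $m,\alpha>0$. A continuous function $\psi:\mathbb R\to\mathbb R$ is an **admissible symbol** of order $m$ and decay exponent $\alpha$ if it has the following properties:

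(i) It can be written as $\psi=\psi_1+\psi_2$, where $\psi_1$ is smooth, $\psi_2$ has compact support and is smooth away from zero, and
$$
|\psi_1^{(j)}(p)|\le C_j\langle p\rangle^{m-j},\qquad |\psi_2^{(j)}(p)|\le C_j|p|^{\alpha-j}\qquad\text{for all } j\ge0 .
$$

(ii) There is $c>0$ with $\psi(p)\ge c|p|^m$ for large $|p|$.

(iii) It is even, and $\psi'(p)>0$ for $p>0$.

From now on $\psi$ is admissible. The operator $T=\psi(p)$ is selfadjoint on $\mathcal H^m$. It acts by convolution with a distribution $t$ which is smooth away from the origin and satisfies
$$
|t^{(j)}(x)|\le C_j\,|x|^{-1-\alpha-j}\qquad\text{for }|x|\ge1 . \tag{2.1}
$$
Indeed, the contribution of $\psi_1$ decays rapidly. If $\psi_2$ is decomposed dyadically, the piece with $|p|\sim2^{-i}$ contributes at most $C_{j,N}\,2^{-i(1+\alpha+j)}\langle 2^{-i}x\rangle^{-N}$, and summing over $i$ gives (2.1).

### 2.2. The Random Potential

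We set $u_n=u(\cdot-n)$ and make the following assumptions in (1.1):

(a) The function $u\in L^\infty(\mathbb R)$ is non-negative, non-zero and supported in $[-R,R]$ for some $R\in\mathbb N$.

(b) The $\omega_n$ are independent, with a common law $\nu$ which is absolutely continuous and compactly supported.

(c) The support of $\nu$ contains zero.

If $\sum_n u_n$ is constant, as for $u=1_{[0,1]}$, condition (c) can be dropped. In that case a common shift of the couplings only adds a constant to $H_\omega$.

### 2.3. Two Classical Estimates

The maximal Cauchy integral of a finite complex measure $\mu$ on $\mathbb R$ is of weak type (see [8, Chapters I and III]):
$$
\Big|\Big\{E\in\mathbb R:\ \sup_{\eta>0}\Big|\int\frac{d\mu(x)}{x-E-i\eta}\Big|>s\Big\}\Big|\le \frac{C\,\|\mu\|}{s}\qquad\text{for all } s>0. \tag{2.2}
$$

We also need *spectral averaging* (see [4, Section 4]). Let $H$ be selfadjoint on a separable Hilbert space, let $u\ge0$ be bounded, and let $N\subset\mathbb R$ be a Borel set of Lebesgue measure zero. Then
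$$
1_N(H+\lambda u)\,u^{1/2}=0\qquad\text{for almost every }\lambda\in\mathbb R. \tag{2.3}
$$

## 3. The Commutator with a Step Function

In this section and the next, $V$ is any bounded real potential, $H=T+V$ and $G(z)=(H-z)^{-1}$. We fix a compact energy interval $J$. Unless stated otherwise, constants depend on $V$ only through a bound for $\|V\|_\infty$.

Let $\theta$ be smooth and non-decreasing, with $\theta=0$ on $(-\infty,-1]$ and $\theta=1$ on $[1,\infty)$. Put $\theta_c=\theta(\cdot-c)$. The commutator $[T,\theta_c]$ has the kernel $t(x-y)\,(\theta_c(y)-\theta_c(x))$. Its sesquilinear form replaces the boundary term in Green's formula, in the same way as the surface layer integrals in [7]. On the support of this kernel,
$$
|x-c|+|y-c|\le|x-y|+2 . \tag{3.1}
$$

### 3.1. Short and Long Ranges

Choose an even $\zeta\in C_0^\infty((-2,2))$ with $\zeta=1$ on $[-1,1]$. Let $T_0$ be the convolution with $\zeta t$. For $j\ge1$, let $T_j$ be the convolution with
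$$
t_j(x)=\big(\zeta(2^{-j}x)-\zeta(2^{1-j}x)\big)\,t(x).
$$
By (2.1), $T-T_0=\sum_{j\ge1}T_j$ with convergence in norm. For an operator $A$ defined on $\mathcal H^m$ we set
$$
\|A\|_{2,m}=\|A\langle p\rangle^{-m}\|_2 .
$$
Finally, we fix $\kappa_0\in C_0^\infty((-1,1))$ with $0\le\kappa_0\le1$ and $\kappa_0=1$ on $[-\frac12,\frac12]$.

**Lemma 3.1.** *The norm $\|[T_0,\theta_c]\|_{2,m}$ is finite and independent of $c$. Moreover, if $0<\tau<\min(\alpha,1)$, $\ell\ge1$ and $\kappa(x)=\kappa_0((x-c)/\ell)$, then*
$$
\|[T,\kappa]\,\langle p\rangle^{-m}\|\le C\,\ell^{-\tau}. \tag{3.2}
$$

*Proof.* The symbol $\psi_0$ of $T_0$ is the convolution of $\psi$ with a Schwartz function, so $|\psi_0'(p)|\le C\langle p\rangle^{m-1}$. For $\chi=\theta_c$ or $\chi=\kappa$, the kernel of $[T_0,\chi]\langle p\rangle^{-m}$ in momentum space is therefore bounded by
$$
C\,\langle q\rangle^{-1}\,\langle p-q\rangle^{|m-1|}\,\big|\widehat{\chi'}(p-q)\big| .
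$$
For $\chi=\theta_c$ this is square integrable. For $\chi=\kappa$, Young's inequality bounds the operator norm by $C/\ell$. By the Schur test, the remaining part satisfies
$$
\|[T-T_0,\kappa]\|\le C\int_{|x|\ge1}|x|^{-1-\alpha}\,(|x|/\ell)^\tau\,dx\le C\ell^{-\tau}. \qquad\square
$$

### 3.2. A-Priori Estimates

Choose $\Lambda$ with $J\subset[1-\Lambda,\Lambda-1]$, and let $P=1_{[-\Lambda,\Lambda]}(H)$. For operators $A$ and $B$ with values in separable Hilbert spaces, define
$$
\|A\|_{\rm L}=\|AP\|_2+\|A\langle p\rangle^{-m}\|,\qquad \|B\|_{\rm R}=\|BP\|_2+\|B\| .
$$
Note that $\|A\|_{\rm L}\le C\|A\|_{2,m}$ and $\|B\|_{\rm L}\le\|B\|_{\rm R}\le2\|B\|_2$. We introduce the maximal function
$$
\mathcal M(A,B)(E)=\sup_{0<\eta\le1}\|A\,G(E+i\eta)\,B^*\| .
$$

**Proposition 3.2.** *If $|h|\le1$ and $h$ is supported in an interval of length $L\ge1$, then*
$$
\|h\|_{\rm R}\le C\sqrt L . \tag{3.3}
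$$
*Furthermore,*
$$
\int_J\mathcal M(A,B)^{1/2}\,dE\le C\,\big(\|A\|_{\rm L}\,\|B\|_{\rm R}\big)^{1/2}. \tag{3.4}
$$

Estimates like (3.4) go back to de Branges and Naboko (see the discussion in [1]). A proof is included in Appendix A. Since (3.4) holds for each fixed potential, the operators $A$ and $B$ may depend on $V$. They must not depend on the energy.

### 3.3. Factorizing the Commutator

**Lemma 3.3.** *Let $0<\sigma<\alpha$. For every $c\in\mathbb R$ there are operators $B_c$ and $D_c$ such that*
$$
[T,\theta_c]=B_c^*D_c,\qquad \|D_c\|_{2,m}+\|B_c\|_{\rm R}\le C . \tag{3.5}
$$
*If $h$ is smooth with bounded derivatives, $|h|\le1$, and the support of $h$ has distance at least $d\ge10$ from $c$, then*
$$
\|D_c\,h\|_2\le C\,d^{-\sigma}\min\big(1,\ d^{-1/2}\|h\|_{L^2}\big). \tag{3.6}
$$

*Proof.* We construct the operators for $c=0$ and translate them. Let $j\ge1$. By (3.1), the kernel of $[T_j,\theta]$ is supported in $Q_j\times Q_j$, where $Q_j=[-2^{j+2},2^{j+2}]$. Expand $t_j$ on $[-2^{j+3},2^{j+3}]$ in a Fourier series $\sum_n\gamma_ne^{i\xi_nx}$. Two integrations by parts and (2.1) give
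$$
|\gamma_n|\le C\,2^{-j(1+\alpha)}\langle n\rangle^{-2}.
$$
With $e_n=e^{i\xi_nx}\,1_{Q_j}$ we obtain
$$
[T_j,\theta]=\sum_n\gamma_n\big(\,|e_n\rangle\langle\theta e_n|-|\theta e_n\rangle\langle e_n|\,\big).
$$
After renumbering and rescaling, this becomes
$$
[T_j,\theta]=\sum_n\lambda_{jn}\,|g_{jn}\rangle\langle h_{jn}|,\qquad \lambda_{jn}\ge0,\qquad \sum_n\lambda_{jn}\le C\,2^{-j\alpha},
$$
where $|g_{jn}|,|h_{jn}|\le2^{-j/2}\,1_{Q_j}$. We define operators with values in $L^2\oplus\ell^2$ by
$$
\begin{aligned}
D_0f&=\Big([T_0,\theta]f,\ \big(\lambda_{jn}^{1/2}\,2^{-j(\sigma-\alpha/2)}\langle h_{jn},f\rangle\big)_{j,n}\Big),\\
B_0f&=\Big(1_{[-3,3]}\,f,\ \big(\lambda_{jn}^{1/2}\,2^{j(\sigma-\alpha/2)}\langle g_{jn},f\rangle\big)_{j,n}\Big).
\end{aligned}
$$
The kernel of $[T_0,\theta]$ is supported in $[-3,3]^2$, so $B_0^*D_0=[T,\theta]$. The squared Hilbert–Schmidt norms of the second components are bounded by $C\sum_j2^{-2j\sigma}$ and $C\sum_j2^{-2j(\alpha-\sigma)}$, respectively. Together with Lemma 3.1 and (3.3), this proves (3.5).

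In $D_0h$ the first component vanishes, and only the indices with $2^{j+2}\ge d$ contribute. Hence
$$
\|D_0h\|_2^2\le C\sum_{2^{j+2}\ge d}2^{-2j\sigma}\min\big(1,\,2^{-j}\|h\|_{L^2}^2\big),
$$
which gives (3.6). $\square$

## 4. Resolvent Estimates in the Presence of Barriers

### 4.1. The Effect of a Single Barrier

We fix $E_0\in\mathbb R$, $r\in(0,1]$ and $C_0>0$, and take $J=[E_0-r,E_0+r]$.

**Definition 4.1.** The potential $V$ has a **barrier of width $\ell$ at $c$** if there is a real potential $\tilde V$ with $\|\tilde V\|_\infty\le C_0$ such that
$$
\tilde V=V\ \text{ on }[c-\ell,c+\ell]\qquad\text{and}\qquad \operatorname{spec}(T+\tilde V)\cap(E_0-3r,E_0+3r)=\varnothing .
$$

Given such a barrier, let $\tilde G$ be the resolvent of $T+\tilde V$, let $\kappa$ be as in Lemma 3.1, and let $\Gamma$ be the circle $|z'-E_0|=2r$. For an operator $D$ with $\|D\|_{2,m}\le C$ we define
$$
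Ff=\Big(D(1-\kappa)f,\ \big(D\,\tilde G(z')\,[T,\kappa]f\big)_{z'\in\Gamma}\Big), \tag{4.1}
$$
where the second component is measured in $L^2(\Gamma,|dz'|)$. The contour serves to make $F$ independent of the energy.

**Lemma 4.2.** *Let $|z-E_0|\le\frac32r$, and let $f\in\mathcal H^m$ satisfy $(H-z)f=0$ on $[c-\ell,c+\ell]$. Then*
$$
\|Df\|\le C\,\|Ff\| . \tag{4.2}
$$
*Moreover, for $g\in\mathcal H^m$ and for bounded smooth $h$ with bounded derivatives,*
$$
\|Fg\|\le\|D(1-\kappa)g\|+C\,\|[T,\kappa]g\|, \tag{4.3}
$$
$$
\|Fh\|_{2,m}\le\|D(1-\kappa)h\|_{2,m}+C\,\|[T,\kappa]\,h\,\langle p\rangle^{-m}\| . \tag{4.4}
$$
*The constants do not depend on $c$ or $\ell$.*

*Proof.* Since the potentials agree on the support of $\kappa$, we have $(T+\tilde V-z)\kappa f=[T,\kappa]f$. Therefore
$$
Df=D(1-\kappa)f+D\,\tilde G(z)\,[T,\kappa]f .
$$
Expressing $\tilde G(z)$ by Cauchy's formula on $\Gamma$ and using the Schwarz inequality gives (4.2). The circle $\Gamma$ has distance at least $r$ from the spectrum of $T+\tilde V$. Hence $\langle p\rangle^m\tilde G(z')$ is uniformly bounded on $\Gamma$, and $\|D\tilde G(z')\|_2\le C$. This yields (4.3) and (4.4). $\square$

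We write $F_c$ for the operator (4.1) formed with $D=D_c$, and set $\tau=\min(\sigma,\frac12)$.

**Corollary 4.3.** *If $\ell\ge20$, then*
$$
\|F_c\|_{2,m}\le C\,\ell^{-\tau}. \tag{4.5}
$$
*If in addition $h\in C_0^\infty$ satisfies $|h|\le1$ and its support has distance at least $d\ge2\ell$ from $c$, then*
$$
\|F_c\,h\|_{2,m}\le C\,d^{-1/2-\sigma}\,\|h\|_{L^2}. \tag{4.6}
$$

*Proof.* For (4.5), use (4.4) with $h=1$ and apply (3.6) and (3.2). For (4.6), note that $\kappa h=0$. Thus $[T,\kappa]h=-\kappa Th$, and by (2.1) this operator has norm at most $C\sqrt\ell\,d^{-1-\alpha}\|h\|_{L^2}$. Now use (4.4) and (3.6). $\square$

### 4.2. A Deterministic Criterion

We now combine barriers on all dyadic scales.

**Theorem 4.4.** *Assume that for all large $k$ the potential $V$ has barriers of width $\sqrt k$ at two points $c_k^\pm$ with*
$$
2^k\le\pm c_k^\pm\le\tfrac32\,2^k .
$$
*Then for almost every $E\in J$, every compact interval $K$ and every $\beta<\alpha$,*
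$$
\limsup_{\eta\searrow0}\big\|\langle x\rangle^\beta\,G(E+i\eta)\,1_K\big\|<\infty . \tag{4.7}
$$

*Proof.* It suffices to consider a fixed $K$ and a fixed $\beta\ge0$. Choose $\sigma\in(\beta,\alpha)$.

*Step 1: Decomposition into shells.* Set $\chi_k=\theta_{c_k^-}-\theta_{c_k^+}$ and
$$
\mathbf D_k=(D_{c_k^-},D_{c_k^+}),\qquad \mathbf B_k=(B_{c_k^-},-B_{c_k^+}),\qquad \mathbf F_k=(F_{c_k^-},F_{c_k^+}).
$$
Then $[T,\chi_k]=\mathbf B_k^*\mathbf D_k$. We only consider $k\ge k_0$, where $k_0\ge400$ is so large that the barriers exist, they do not meet $K$, and $\chi_k=1$ on $K$. Put
$$
\rho_*=\chi_{k_0+1},\qquad \rho_i=\chi_{i+1}-\chi_i\quad(i>k_0).
$$
Then $\rho_i=\rho_i(1-\chi_{i-1})$, and for $k\ge k_0+3$,
$$
1=\rho_*+\sum_{i=k_0+1}^{k-2}\rho_i+(1-\chi_{k-1}). \tag{4.8}
$$
The functions $\rho_*$ and $\rho_i$ in this sum are supported at distance at least $2^{k-3}$ from $c_k^\pm$.

Let $z=E+i\eta$ with $E\in J$ and $0<\eta\le r$. Let $f=G(z)1_K\varphi$ with $\|\varphi\|\le1$. Applying $H-z$ to $(1-\chi_k)f$ shows that
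$$
(1-\chi_k)f=-G(z)\,\mathbf B_k^*\,\mathbf D_kf . \tag{4.9}
$$

*Step 2: Choice of the energy.* For almost every $E\in J$ there is a constant $C$, now depending on $E$ and $V$, such that for all $k\ge k_0+3$ and $k_0<i\le k-2$,
$$
\begin{aligned}
\mathcal M(\mathbf F_k\rho_i,\mathbf B_{i-1})&\le C\,k^6\,2^{i/2}\,2^{-k(1/2+\sigma)},\\
\mathcal M(\mathbf F_k\rho_*,1_K)&\le C\,k^6\,2^{-k(1/2+\sigma)},\\
\mathcal M(\rho_k,\mathbf B_{k-1})&\le C\,k^6\,2^{k/2}.
\end{aligned}\tag{4.10}
$$
To see this, divide each left side by the powers of two on its right side. By (3.4), (3.5), (4.6) and (3.3), the square roots of these quotients have uniformly bounded integrals over $J$. There are at most $k$ of them for each $k$. Their sum with weights $k^{-3}$ is therefore finite almost everywhere, which is (4.10). We may also assume that $\mathcal M(\mathbf D_k,1_K)$ and $\mathcal M(\chi_k,1_K)$ are finite for every $k$.

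The gain from the barriers enters through $X_k=\mathcal M(\mathbf F_k,\mathbf B_{k-1})$. By (3.4) and (4.5),
$$
\int_JX_k^{1/2}\,dE\le C\,k^{-\tau/4}.
$$
Hence $\sum_kk^{-1}X_k^{1/2}<\infty$ almost everywhere. By Kronecker's lemma we may assume that
$$
\sum_{j\le k}X_j^{1/2}=o(k). \tag{4.11}
$$
We fix an energy with all these properties. The remaining estimates are uniform in $\eta$ and $\varphi$.

*Step 3: The recursion.* Set
$$
n_k=2^{k/2}\,\|\mathbf D_kf\|,\qquad S_k=1+\sum_{i=k_0}^kn_i .
$$
By (4.2), $\|\mathbf D_kf\|\le C\|\mathbf F_kf\|$. Insert (4.8) in front of $f$, and use (4.9) with the indices $k-1$ and $i-1$. Together with (4.10), this gives
$$
n_k\le C\,X_k\,n_{k-1}+C\,k^6\,2^{-\sigma k}\,S_{k-1}\qquad(k\ge k_0+3). \tag{4.12}
$$
The inequality $s\le e^{2\sqrt s}$ and (4.11) imply that, uniformly in $i<k$,
$$
\prod_{j=i+1}^k\big(2^\sigma C\,X_j\big)\le\exp\Big(C'\sum_{j\le k}X_j^{1/2}\Big)=e^{o(k)} .
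$$
Iterating (4.12) and using that $S_k$ is increasing, we obtain
$$
n_k\le e^{o(k)}\,2^{-\sigma k}\,S_{k-1}.
$$
Consequently $S_k\le(1+e^{o(k)}2^{-\sigma k})\,S_{k-1}$. The initial value $S_{k_0+2}$ is bounded by the choice of $E$. Thus all $S_k$ are uniformly bounded, and $n_k\le e^{o(k)}2^{-\sigma k}$.

Finally, (4.9) and the last line of (4.10) give
$$
\|\rho_kf\|\le C\,k^6\,n_{k-1}\le e^{o(k)}\,2^{-\sigma k}.
$$
On the support of $\rho_k$ we have $\langle x\rangle^\beta\le C\,2^{\beta k}$. Since $\beta<\sigma$, the weighted norms are summable over $k\ge k_0+3$. The remaining part $\chi_{k_0+3}f$ is bounded by the choice of $E$. $\square$

## 5. Construction of Barriers

### 5.1. Opening a Gap at a Prescribed Energy

The following lemma is a version of Bragg reflection in which the couplings take only two values.

**Lemma 5.1.** *For every $E_0\in\mathbb R$ outside a countable set the following holds. If $\varepsilon\ne0$ is sufficiently small, there is a sequence $s\in\{0,1\}^{\mathbb Z}$ with*
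$$
E_0\notin\operatorname{spec}\Big(T+\varepsilon\sum_ns_nu_n\Big).
$$

*Proof.* For $E_0<\psi(0)$ take $s=0$. The function $\hat u$ is entire and not identically zero. After excluding countably many energies, we may therefore assume that
$$
E_0=\psi(q_0),\qquad q_0>0,\qquad q_0/\pi\notin\mathbb Q,\qquad b:=\hat u(2q_0)/\pi\ne0 .
$$
Set $a=\hat u(0)/2$. For small $\varepsilon$, define $q>0$ by $\psi(q)=E_0-\varepsilon a$, so that $q\to q_0$ as $\varepsilon\to0$. Let $s_n=1$ if $\cos(2qn)>0$ and $s_n=0$ otherwise, and put $U=\sum_ns_nu_n$. Finally, let $\Pi$ be the projection onto the momenta $|p|\le\delta:=|\varepsilon|^{2/3}$.

We first show that
$$
\|\Pi\,h\,\Pi\|\to0\quad\text{as }\varepsilon\to0,\qquad\text{for }h=U-a\ \text{ and }\ h=Ue^{-2iqx}-b . \tag{5.1}
$$
Given $\epsilon'>0$, there are a large $L$ and a neighborhood of $q_0$ in which any $L$ consecutive points $2qn$ mod $2\pi$ have discrepancy at most $\epsilon'$. This follows from the Erdős–Turán inequality [15, Chapter 2], because $q_0/\pi$ is irrational. The functions $1_{\{\cos\phi>0\}}$ and $1_{\{\cos\phi>0\}}e^{-i\phi}$ have bounded variation, with means $1/2$ and $1/\pi$. By Koksma's inequality, the sliding average $h_L(x)=L^{-1}\int_x^{x+L}h$ thus satisfies
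$$
\|h_L\|_\infty\le C\big(\epsilon'+L^{-1}+|q-q_0|\big).
$$
On the other hand, $h-h_L=\Phi'=i[p,\Phi]$, where $\Phi(x)=-\int_0^L(1-y/L)\,h(x+y)\,dy$. Hence
$$
\|\Pi(h-h_L)\Pi\|\le\delta L\,\|h\|_\infty .
$$
Letting first $\varepsilon\to0$, and then $\epsilon'\to0$ and $L\to\infty$, proves (5.1).

Now suppose that $E_0\in\operatorname{spec}(T+\varepsilon U)$ along a sequence $\varepsilon\to0$. Choose unit vectors $f\in\mathcal H^m$ with
$$
\big\|\big(T-\psi(q)+\varepsilon(U-a)\big)f\big\|\le\varepsilon^2 . \tag{5.2}
$$
Write $f=e^{iqx}f_++e^{-iqx}f_-+g$ with $f_\pm=\Pi(e^{\mp iqx}f)$. By Definition 2.1 (iii), $|\psi(p)-\psi(q)|\ge c\,\delta$ on the Fourier support of $g$. Therefore $\|g\|\le C|\varepsilon|/\delta\to0$.

For $|p|\le\delta$ we have
$$
\psi(\pm q+p)-\psi(q)=\pm\psi'(q)\,p+O(|\varepsilon|^{4/3}).
$$
Apply $\Pi e^{\mp iqx}$ to the vector in (5.2), divide by $\varepsilon$, and use (5.1). This gives
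$$
\begin{pmatrix}v\,p&b\\ \bar b&-v\,p\end{pmatrix}\begin{pmatrix}f_+\\f_-\end{pmatrix}\longrightarrow0,\qquad v=\frac{\psi'(q)}{\varepsilon}.
$$
The square of this selfadjoint matrix is $v^2p^2+|b|^2\ge|b|^2$. Hence $f_\pm\to0$, contradicting $\|f\|=1$. $\square$

### 5.2. Barriers in the Random Potential

Since $\nu$ has no atoms, zero is not an isolated point of its support. For $E_0$ as in Lemma 5.1 we can therefore take $\varepsilon\in\operatorname{supp}\nu$. Put $W=\varepsilon\sum_ns_nu_n$, and choose $r\in(0,1]$ and $\delta_0>0$ with
$$
\operatorname{dist}\big(E_0,\operatorname{spec}(T+W)\big)\ge4r,\qquad \delta_0\,\Big\|\sum_nu_n\Big\|_\infty\le r .
$$
For $c\in\mathbb Z$, consider the event
$$
|\omega_{c+n}-\varepsilon s_n|<\delta_0\qquad\text{for all }|n|\le\ell+R . \tag{5.3}
$$
On this event the potential has a barrier of width $\ell$ at $c$. Indeed, let $\tilde V$ have the couplings $\omega_{c+n}$ for $|n|\le\ell+R$, and the couplings $\varepsilon s_n$ at all other sites $c+n$. Then $\|\tilde V-W(\cdot-c)\|_\infty\le r$. For $\ell\ge1$, the event (5.3) has probability at least $e^{-C\ell}$.

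**Proposition 5.2.** *Almost surely, the resolvent of $H_\omega$ satisfies (4.7) for almost every $E\in\mathbb R$, every compact interval $K$ and every $\beta<\alpha$.*

*Proof.* Take $\ell=\sqrt k$. Each of the intervals $\pm[2^k,\frac322^k]$ contains at least $2^k/(C\sqrt k)$ integers for which the events (5.3) are independent. The probability that none of them occurs is at most
$$
\exp\big(-2^ke^{-C\sqrt k}/(C\sqrt k)\big),
$$
which is summable in $k$. By the Borel–Cantelli lemma, Theorem 4.4 applies almost surely on $[E_0-r,E_0+r]$. Countably many such intervals cover $\mathbb R$ up to a countable set. $\square$

## 6. Analysis of the Random Operator

### 6.1. Pure Point Spectrum

The passage from resolvent bounds to eigenfunctions follows [17, 10]. We give the argument in the form needed here.

**Lemma 6.1.** *Let $H=T+V$ with $V$ bounded. Let $Z\subset\mathbb R$ be a Borel set of full measure which contains no eigenvalue of $H$ and on which*
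$$
\limsup_{\eta\searrow0}\|G(E+i\eta)\,u^{1/2}\|<\infty .
$$
*Then for almost every $\lambda$, the operator $H_\lambda=H+\lambda u$ has the following properties:*

(i) *The range of $u^{1/2}$ lies in its pure point subspace.*

(ii) *If $H_\lambda f=Ef$ and $uf\ne0$, then $E\in Z$ and $f=-\lambda\lim_{\eta\searrow0}G(E+i\eta)\,uf$.*

*Proof.* By (2.3) we may assume that $1_{\mathbb R\setminus Z}(H_\lambda)\,u^{1/2}=0$. Let $E\in Z$. The operators $\mathcal K(z)=u^{1/2}G(z)u^{1/2}$ are compact. By the resolvent identity, $\mathcal K(E+i\eta)$ is Lipschitz continuous in small $\eta>0$. It therefore converges in norm to a compact operator $\mathcal K$. Moreover,
$$
(H_\lambda-z)^{-1}u^{1/2}\,\big(1+\lambda\mathcal K(z)\big)=G(z)\,u^{1/2}.
$$

Let $\mu$ be the spectral measure of $H_\lambda$ for a vector $u^{1/2}h$. If $1+\lambda\mathcal K$ is invertible, the last identity shows that $\int(x-E)^{-2}d\mu(x)<\infty$. For any finite positive measure, the energies with this property form a $\mu$-null set, since at such energies $\mu([E-s,E+s])=O(s^2)$.

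If $1+\lambda\mathcal K$ is not invertible, there is $g\ne0$ with $g=-\lambda\mathcal Kg$. By the spectral theorem, $f=\lim_{\eta\searrow0}G(E+i\eta)u^{1/2}g$ exists and satisfies
$$
(H-E)f=u^{1/2}g,\qquad \lambda\,u^{1/2}f=-g .
$$
Thus $E$ is an eigenvalue of $H_\lambda$. Hence $\mu$ is carried by the countable set of eigenvalues, proving (i).

In (ii), $E\notin Z$ would imply $u^{1/2}f=u^{1/2}\,1_{\mathbb R\setminus Z}(H_\lambda)f=0$. So $E\in Z$. Furthermore,
$$
-\lambda\,G(E+i\eta)\,uf=f+i\eta\,G(E+i\eta)f,
$$
and the last term tends to zero because $E$ is not an eigenvalue of $H$. $\square$

The next lemma makes a covering condition on $u$ unnecessary.

**Lemma 6.2.** *If $u_n\,e^{-isH_\omega}f=0$ for all $n\in\mathbb Z$ and $s\in\mathbb R$, then $f=0$.*

*Proof.* Duhamel's formula gives $e^{-isH_\omega}f=e^{-isT}f$. Thus $u\,e^{-isT}f=0$ for all $s$. This property is preserved by the spectral projections of $T$, so we may assume that $\hat f$ has compact support. Then
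$$
2\pi\,(e^{-isT}f)(x)=\int_0^\infty e^{-is\psi(q)}\big(\hat f(q)\,e^{iqx}+\hat f(-q)\,e^{-iqx}\big)\,dq
$$
is continuous, and it vanishes for all $s$ and all $x$ in the essential support of $u$. Since $\psi$ is injective on $(0,\infty)$, for each such $x$ the bracket vanishes for almost every $q$. Taking two different values of $x$ gives $\hat f=0$. $\square$

We can now prove our main result.

**Theorem 6.3 (localization at all energies).** *Let $\psi$ be an admissible symbol with decay exponent $\alpha$, and assume (a)–(c). Then, almost surely, $H_\omega$ has pure point spectrum, and every eigenfunction $f$ satisfies*
$$
\langle x\rangle^\beta f\in L^2(\mathbb R)\qquad\text{for all }\beta<\alpha .
$$

*Proof.* Fix $n$. By Proposition 5.2, Lemma 6.1 applies almost surely to $H=H_\omega$ and the function $u_n$. Here $Z$ is the set of non-eigenvalues at which (4.7) holds for all $K$ and all $\beta<\alpha$. By part (ii) of the lemma and Fatou's lemma, the eigenfunctions considered there have the asserted decay.

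Let $\omega_n'$ be an independent copy of $\omega_n$. Given $\omega$, the variable $\lambda=\omega_n'-\omega_n$ has an absolutely continuous law. Also, $H_\omega+\lambda u_n$ has the same law as $H_\omega$. It follows that, almost surely and for all $n$, the range of $u_n^{1/2}$ lies in the pure point subspace of $H_\omega$, and all eigenfunctions with $u_nf\ne0$ decay as asserted. (The exceptional events are analytic sets, so Fubini's theorem applies.)

The continuous subspace is invariant under $e^{-isH_\omega}$ and is annihilated by every $u_n$. It is therefore trivial by Lemma 6.2. The same lemma shows that each eigenfunction satisfies $u_nf\ne0$ for some $n$. $\square$

### 6.2. Exponential Decay

If the kernel of $T$ decays exponentially, we can use barriers of a fixed width. These occur with positive density.

**Theorem 6.4.** *In the setting of Theorem 6.3, assume that for some $\mu>0$,*
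$$
|t(x)|+|t'(x)|\le C\,e^{-2\mu|x|}\qquad\text{for }|x|\ge1 . \tag{6.1}
$$
*Then, almost surely, for every eigenfunction $f$ of $H_\omega$ there is $\gamma>0$ with $e^{\gamma|x|}f\in L^2(\mathbb R)$.*

*Proof.* By the proof of Theorem 6.3, it suffices to establish (4.7) almost surely for almost every $E$, with $\langle x\rangle^\beta$ replaced by $e^{\gamma|x|}$ for some $\gamma=\gamma(E)>0$. We fix $K$ and an interval $J=[E_0-r,E_0+r]$ as in Section 5.2. We treat the right half-line, the left one being analogous.

*Step 1: A factorization with exponential weights.* Let $w_c(x)=1/\cosh(\mu(x-c))$. By (3.1) and (6.1), the kernel of $w_c^{-1}[T-T_0,\theta_c]\,w_c^{-1}$ and its $y$-derivative are bounded by $Ce^{-\mu|x-c|-\mu|y-c|}$. Hence
$$
A_c=w_c^{-1}\,[T-T_0,\theta_c]\,w_c^{-1}\,\langle p\rangle
$$
is a Hilbert–Schmidt operator. In this proof we use
$$
D_c=\big([T_0,\theta_c],\ \langle p\rangle^{-1}w_c\big),\qquad B_c=\big(1_{[c-3,c+3]},\ A_c^*w_c\big).
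$$
These operators again satisfy (3.5). At a barrier of width $\ell\ge20$ we define $F_c$ by (4.1). Since $\|D_c(1-\kappa)\|_2\le Ce^{-\mu\ell/2}$, the estimate (4.5) remains valid.

*Step 2: Passing to the next barrier.* Suppose that there is a barrier of width $\ell$ at $c'\ge c+3\ell$. We claim that
$$
\|F_{c'}(1-\theta_c)f\|\le C\,e^{-\mu\ell}\,\|D_cf\|\qquad\text{for all }f\in\mathcal H^m. \tag{6.2}
$$
We estimate the two terms in (4.3). The first is $\|\langle p\rangle^{-1}w_{c'}(1-\theta_c)f\|$. The function $w_{c'}(1-\theta_c)/w_c$ and its derivative are bounded by $Ce^{-\mu\ell}$. As a multiplier on $\mathcal H^{-1}$ it therefore has norm at most $Ce^{-\mu\ell}$.

The second term is $\|\kappa T(1-\theta_c)f\|$. The kernel of $\kappa T(1-\theta_c)w_c^{-1}$ vanishes for $x<c+2\ell$. Together with its $y$-derivative, it is bounded by $Ce^{-2\mu(x-c)-\mu|y-c|}$. So this operator maps $\mathcal H^{-1}$ to $L^2$ with norm at most $Ce^{-\mu\ell}$. This proves (6.2).

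Let $f=G(E+i\eta)1_K\varphi$ with $0<\eta\le r$ and $\|\varphi\|\le1$, and let $c>\max K+1$. Then $\theta_cf=G(E+i\eta)B_c^*D_cf$. Combining this with (4.2) and (6.2) gives
$$
\|D_{c'}f\|\le X\,\|D_cf\|,\qquad \|1_{[c+1,c'+1]}\,f\|\le Y\,\|D_cf\|, \tag{6.3}
$$
where
$$
X=C\big(\mathcal M(F_{c'},B_c)+e^{-\mu\ell}\big),\qquad Y=\mathcal M(1_{[c+1,c'+1]},B_c).
$$
The constant $C$ is independent of $\ell$.

*Step 3: The ergodic theorem.* Take $\ell\in\{2^5,2^6,\dots\}$. Call a multiple $c$ of $3\ell+2R+1$ *marked* if (5.3) holds. These events are independent and have the same positive probability. Let $\mathbb E_0$ denote the expectation conditioned on $0$ being marked. The shift to the next marked point is an induced transformation of a Bernoulli shift. It therefore preserves the conditioned measure and is ergodic.

Form $X$ and $Y$ with $c=0$ and with $c'$ the next marked point. By (3.4), (4.5) and (3.3),
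$$
\int_J\mathbb E_0X^{1/2}\,dE\le C\,\ell^{-\tau/2},\qquad \int_J\mathbb E_0Y^{1/2}\,dE\le C\,\mathbb E_0\big[(c')^{1/4}\big]<\infty .
$$
The first bound is summable over our values of $\ell$. Hence for almost every $E\in J$ we can choose $\ell$ with $\mathbb E_0X^{1/2}<1$ and $\mathbb E_0Y^{1/2}<\infty$. Jensen's inequality then gives $\mathbb E_0\log X<0$.

Let $c_1<c_2<\cdots$ be the marked points beyond $\max K+1$. Let $X_j$ and $Y_j$ be the factors in (6.3) for the pair $(c_j,c_{j+1})$. All our constructions are covariant under shifts. By Birkhoff's theorem, almost surely,
$$
\frac1j\log(X_1\cdots X_j)\to\mathbb E_0\log X<0,\qquad \frac1j\log^+Y_j\to0,\qquad \frac{c_j}j\to\mathbb E_0\,c'<\infty .
$$
By (3.4), $\|D_{c_1}f\|$ and the norm of $f$ on any bounded interval are bounded uniformly in $\eta$ and $\varphi$, for almost every $E$. Iterating (6.3) now gives the exponential bound, uniformly in $\eta$ and $\varphi$. Fubini's theorem allows us to exchange "almost every $E$" and "almost surely". $\square$

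### 6.3. Example: Fractional and Relativistic Kinetic Energies

For every $\alpha>0$, the symbol $\psi(p)=|p|^\alpha$ is admissible with order and decay exponent equal to $\alpha$. To verify this, take $\psi_2=\zeta\psi$. By Theorem 6.3, the operator
$$
(-\Delta)^{\alpha/2}+\sum_n\omega_n\,u(x-n)
$$
almost surely has an orthonormal basis of eigenfunctions.

For $M,m>0$, the symbol $\psi(p)=(p^2+M^2)^{m/2}$ is admissible with $\psi_2=0$. It extends holomorphically to the strip $|\operatorname{Im}p|<M$, with symbol estimates in each smaller strip. Shifting the contour in the Fourier integral gives (6.1) for every $\mu<M/2$. In particular, by Theorem 6.4, the relativistic operator
$$
\sqrt{-\Delta+M^2}+\sum_n\omega_n\,u(x-n)
$$
almost surely has an orthonormal basis of exponentially decaying eigenfunctions.

In both examples the couplings may be taken uniformly distributed on $[0,\lambda]$ or $[-\lambda,\lambda]$, with any $\lambda>0$.

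## Appendix A. Proof of the A-Priori Estimates

This appendix proves Proposition 3.2.

*Proof of (3.3).* Let $w(x)=(x-y+i)^{-1}$ with $y\in\mathbb R$. It suffices to bound $\|wP\|_2$ uniformly in $y$, because (3.3) then follows by summing the squared norms over unit intervals. For large $N$, set
$$
g(p)=\zeta(p/N),\qquad \phi(p)=\frac{1-g(p)}{\psi(p)} .
$$
Then $\|\phi\|_\infty+\|\phi'\|_\infty\to0$ as $N\to\infty$. Thus the operator
$$
Q=w\,\phi(p)\,w^{-1}=\phi(p)-i\,w\,\phi'(p)
$$
has arbitrarily small norm. From $P=g(p)P+\phi(p)(H-V)P$ we see that $\mathcal X=wP$ solves
$$
\mathcal X=w\,g(p)\,P+Q\,\big(\mathcal X\,HP-V\mathcal X\big).
$$
For large $N$, the last term defines a contraction in $\mathcal X$, both on the bounded operators and on the Hilbert–Schmidt class. The first term is Hilbert–Schmidt, with a bound independent of $y$. The unique bounded solution is therefore Hilbert–Schmidt, with a uniform bound. $\square$

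*Proof of (3.4).* For $E\in J$ and $0<\eta\le1$, the operator $\langle p\rangle^m(1-P)G(E+i\eta)$ is uniformly bounded. Hence
$$
\|A(1-P)G(E+i\eta)B^*\|\le C\,\|A\|_{\rm L}\|B\|_{\rm R}.
$$
It remains to treat $\mathcal Y(z)=AP\,G(z)\,(BP)^*$. Applying (2.2) to spectral measures gives, for all vectors $f$ and $g$,
$$
\int_J\sup_{\eta>0}|\langle f,G(E+i\eta)g\rangle|^{1/2}\,dE\le C\,\big(\|f\|\,\|g\|\big)^{1/2}. \tag{A.1}
$$
Choose orthonormal bases $(e_i)$ and $(e_j')$ of the target spaces of $A$ and $B$, and independent standard complex Gaussian variables $\xi_i,\xi_j'$. Put
$$
f=\sum_i\xi_i\,(AP)^*e_i,\qquad g=\sum_j\xi_j'\,(BP)^*e_j' .
$$
Then $\mathbb E\|f\|^2=\|AP\|_2^2$ and $\mathbb E\|g\|^2=\|BP\|_2^2$.

Given $\xi'$, the variable $\langle f,G(z)g\rangle$ is Gaussian with standard deviation $\|\sum_j\xi_j'\,\mathcal Y(z)e_j'\|$. For any unit vector $v$, this norm dominates the modulus of a Gaussian variable with standard deviation $\|\mathcal Y(z)^*v\|$. Consequently,
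$$
\|\mathcal Y(z)\|^{1/2}\le C\;\mathbb E\,|\langle f,G(z)g\rangle|^{1/2}.
$$
Take the supremum over $\eta$, integrate over $J$, and apply (A.1) and Jensen's inequality. This gives (3.4). $\square$
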